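# Neumann and Dirichlet eigenvalues without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mu_{k+d}<\lambda_k$ for every $k$ and every bounded open set in $\mathbb R^d$, $d\ge 9$. Thus in these dimensions the Levine–Weinberger inequality holds without convexity. For $3\le d\le 8$ we prove it for all $k$ beyond an absolute constant. We also prove Filonov's conjecture that the index shift grows exponentially with the dimension, and we obtain the conjectured order $k^{1-1/d}$ for the shift on every Lipschitz domain.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be nonempty, bounded and open. Let $\lambda_1\le\lambda_2\le\cdots$ and $0=\mu_1\le\mu_2\le\cdots$ be the min–max values of $\int|\nabla u|^2/\int|u|^2$ on $H^1_0(\Omega)$ and on $H^1(\Omega)$. These are the Dirichlet eigenvalues and, when the Neumann spectrum is discrete, the Neumann eigenvalues. Put
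$$N_D(\lambda)=\#\{j:\lambda_j\le\lambda\},\qquad N_N(\lambda)=\#\{j:\mu_j<\lambda\}.$$

### Known results

Payne [P] for $d=2$, and Levine and Weinberger [LW] for all $d$, proved that convex domains satisfy
$$\mu_{k+d}\le\lambda_k\qquad\text{for all }k.\tag{1}$$
It is conjectured that (1) holds for all domains; see [BLP, LMP]. The best previous results are the following.

* For general domains and all $k$, one has only $\mu_{k+1}<\lambda_k$, due to Friedlander [Fr] and Filonov [F1].
* Rohleder [R] proved (1) for simply connected planar Lipschitz domains.
* The inequality $\mu_3<\lambda_1$ was proved by Tang and Zhang [TZ] for $d=2$ and by Filonov [F3] for $d\ge3$.
* Filonov [F2] obtained an index shift of at least $c(e/2)^d$ when $k=1$ or $\Omega$ is convex. He conjectured an exponential shift for all $k$ and all domains [F2, Conjecture 1.5].
* For Lipschitz domains, Safarov and Filonov [SF] proved $N_N-N_D\ge c_\Omega\lambda^{(d-3)/2}$. This gives a shift $c_\Omega k^{1-3/d}$ [FG]. The conjectured order is $k^{1-1/d}$; see [SF, Remark 4.3] and [FG]. Freitas and Gama [FG] proved it for large $k$ under a non-periodicity assumption on the billiard flow.

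### New results

Theorems 1–3 hold for every nonempty bounded open $\Omega\subset\mathbb R^d$ and every $k\ge1$.

**Theorem 1.** If $d\ge9$, then $\mu_{k+d}<\lambda_k$.

**Theorem 2.** There is an absolute constant $c>0$ such that, for all $d\ge2$,
$$N_N(\lambda_k)-k\ge c\,(e/2)^d .$$
For $d\ge6$ we also have $N_N(\lambda_k)-k\ge c\,d^{-2}k^{(d-5)/(d-2)}$.

**Theorem 3.** If $d\ge3$ and $0<\beta<\frac{(d-2)^2}{2d(d+2)}$, then $N_N(\lambda_k)-k\ge c\,k^\beta$ with $c=c(d,\beta)>0$.

**Theorem 4.** If $\Omega\subset\mathbb R^d$, $d\ge2$, is a bounded Lipschitz domain, there is $c_\Omega>0$ such that
$$N_N(\lambda)-N_D(\lambda)\ge c_\Omega\lambda^{(d-1)/2}\qquad\text{for all }\lambda>0.$$
Consequently $N_N(\lambda_k)-k\ge c'_\Omega k^{1-1/d}$ for all $k$, with $c'_\Omega>0$.

Theorem 2 proves Filonov's conjecture. The exponent in Theorem 4 is optimal, as a cube shows. By Theorems 1 and 3, there are at most finitely many pairs $(d,k)$ with $d\ge3$ for which (1) can fail on some domain. We do not prove (1) in full for $2\le d\le8$, and we do not show that $c'_\Omega$ can be chosen independently of $\Omega$.

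### Method

We start from the mechanism that Lotoreichik and Rohleder [LR], following [F1, LW], use for mixed boundary conditions. One enlarges a span of eigenfunctions by solutions of the Helmholtz equation for which the cross terms vanish, such as a plane wave.

We use all superpositions of plane waves, and compare their Gram operator $T$ with the Gram operator $T'$ of their gradients. If the index shift is small, the eigenvalues of $T'$ dominate those of $T$ after a few are removed. Those few must then account for the explicit quantity $\operatorname{tr}T^2-\operatorname{tr}T'^2$. A dispersive estimate shows that they cannot.

The identity $\operatorname{tr}(T'-T)=0$ is Friedlander's observation. Counting signs of eigenvalues through traces and Hilbert–Schmidt norms is in the spirit of [SF, F2].

## 2. Plane waves and the index shift

By scaling we work at $\lambda=1$. Let $\chi$ be the indicator of $\Omega$, let $\hat\chi(\zeta)=\int_\Omega e^{-i\zeta\cdot x}dx$, and let $S=S^{d-1}$. Define
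$$q(u,v)=\int_\Omega(\nabla u\cdot\nabla\bar v-u\bar v)\,dx,\qquad Ef(x)=\frac1{\sqrt{2(2\pi)^d}}\int_Sf(\theta)e^{i\theta\cdot x}d\theta .$$
On $L^2(S)$ set
$$T=E^*\chi E,\qquad T'=\sum_{j=1}^d\theta_jT\theta_j,\qquad K=T'-T .$$
The operators $T$ and $T'$ are nonnegative and of trace class. The kernel of $T$ is $\frac12(2\pi)^{-d}\hat\chi(\theta-\theta')$, and that of $T'$ has the extra factor $\theta\cdot\theta'$. Thus
$$\langle Kf,g\rangle=q(Ef,Eg),\qquad \operatorname{tr}K=0 .$$
Let $n$ be the number of negative eigenvalues of $K$. Since $\hat\chi(0)>0$, we have $K\ne0$, and so $n\ge1$.

The next lemma is the argument of [F1, LR].

**Lemma 5.** $N_N(1)\ge N_D(1)+n$.

*Proof.* Let $D$ be the span of the Dirichlet eigenfunctions with eigenvalues at most $1$. Let $L$ be a finite-dimensional space of functions $Ef$ on which $q$ is negative definite. Since $-\Delta Ef=Ef$, we have $q(u,v)=0$ for $u\in D$, $v\in L$. In particular $D\cap L=\{0\}$.

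Suppose that $N_N(1)<\dim D+\dim L$. Then some nonzero $w=u+v\in D\oplus L$ is orthogonal to the Neumann spectral subspace for $[0,1)$. Hence
$$0\le q(w,w)=q(u,u)+q(v,v)\le0 .$$
It follows that $v=0$ and that $u\in H_0^1(\Omega)$ is a Neumann eigenfunction with eigenvalue $1$. Its extension by zero is then an $L^2$ solution of $-\Delta u=u$ on $\mathbb R^d$, so it vanishes. This is a contradiction. ∎

Write $N=N_N(1)$. All the theorems are trivial if $N=\infty$, so we assume that $N$, and hence $n$, is finite.

## 3. An inequality involving only the volume

In this section $d\ge3$. Let $\omega_d$ be the volume of the unit ball, and put
$$W=\frac{\omega_d|\Omega|}{(2\pi)^d},\qquad b_d=\frac{\omega_d}{\omega_{d-1}}=\int_{-1}^1(1-v^2)^{\frac{d-1}2}dv,$$
$$A_d=\frac{4b_d}{d-1}\Big(\frac d{d-2}\Big)^2\omega_d^{-4/d},\qquad B_d=\frac{(d+3)^2}{8d\,b_{d+4}} .$$
The shape of $\Omega$ enters only through the two moments
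$$M_i=\frac1{(2\pi)^d|\Omega|}\int_{|\zeta|<2}|\zeta|^i\Big(1-\frac{|\zeta|^2}4\Big)^{\frac{d-1}2}|\hat\chi(\zeta)|^2d\zeta,\qquad i=0,1 .$$
Let $t_1\ge t_2\ge\cdots$ be the eigenvalues of $T$. We first estimate them by the standard device of integrating the Schrödinger group in time.

**Lemma 6.** $\displaystyle\sum_{j\le n}t_j^2\le\Big(\frac d{d-2}\Big)^2n^{1-2/d}\Big(\frac W{\omega_d}\Big)^{4/d}$.

*Proof.* The nonzero $t_j$ are also the nonzero eigenvalues of $\tilde T=\chi EE^*\chi$ on $L^2(\Omega)$. For $f,g\in L^2(\Omega)$, extended by zero, the free Schrödinger group satisfies
$$\langle e^{it\Delta}f,g\rangle=\int_0^\infty e^{-it\tau}\varrho(\tau)\,d\tau,\qquad \varrho(\tau)=\frac{\tau^{d/2-1}}{2(2\pi)^d}\int_S\hat f(\sqrt\tau\theta)\,\overline{\hat g(\sqrt\tau\theta)}\,d\theta .$$
Here $\varrho$ is continuous and integrable, and $\varrho(1)=\langle\tilde Tf,g\rangle$. The kernel of $e^{it\Delta}$ has modulus $(4\pi|t|)^{-d/2}$, so the left side is integrable in $t$.

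Let $\Pi$ be the projection onto the first $n$ eigenvectors of $\tilde T$. Fourier inversion gives
$$\Pi\tilde T\Pi=\frac1{2\pi}\int_{\mathbb R}e^{it}\,\Pi e^{it\Delta}\Pi\,dt .$$
Taking Hilbert–Schmidt norms, we obtain
$$\Big(\sum_{j\le n}t_j^2\Big)^{1/2}\le\frac1{2\pi}\int_{\mathbb R}\min\Big\{\sqrt n,\frac{|\Omega|}{(4\pi|t|)^{d/2}}\Big\}dt=\frac d{d-2}\,n^{\frac12-\frac1d}\,\frac{|\Omega|^{2/d}}{4\pi^2}.$$
Finally, $|\Omega|^{2/d}/(4\pi^2)=(W/\omega_d)^{2/d}$. ∎

**Lemma 7.** $M_1\le A_d\,n^{1-2/d}\,W^{4/d-1}$.

*Proof.* We have $T'\ge T$ on a subspace of codimension $n$. By the min–max principle, the $j$-th eigenvalue of $T'$ is at least $t_{j+n}$. Hence
$$\operatorname{tr}T^2-\operatorname{tr}T'^2\le\sum_{j\le n}t_j^2 .$$
To compute the left side, use the formula for the convolution of the sphere measure with itself:
$$\iint_{S\times S}F(\theta-\theta')\,d\theta\,d\theta'=(d-1)\omega_{d-1}\int_{|\zeta|<2}F(\zeta)\Big(1-\frac{|\zeta|^2}4\Big)^{\frac{d-3}2}\frac{d\zeta}{|\zeta|}.\tag{2}$$
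For $\zeta=\theta-\theta'$ we have $1-(\theta\cdot\theta')^2=|\zeta|^2(1-|\zeta|^2/4)$. Therefore
$$\operatorname{tr}T^2-\operatorname{tr}T'^2=\frac1{4(2\pi)^{2d}}\iint\big(1-(\theta\cdot\theta')^2\big)|\hat\chi(\theta-\theta')|^2d\theta\,d\theta'=\frac{d-1}{4b_d}\,WM_1 .$$
Now apply Lemma 6. ∎

The next lemma adds a second moment to Kröger's trace argument [K].

**Lemma 8.** $\displaystyle\frac WN\le\frac{2(d+2)}{d+4}\,(M_0+B_dM_1)$.

*Proof.* Let $G$ be the operator on $L^2(\{|\xi|<1\})$ with kernel
$$(2\pi)^{-d}(1-\xi\cdot\xi')\,\hat\chi(\xi-\xi').$$
It is a difference of nonnegative trace class operators. We have $\langle Gf,f\rangle=-q(u,u)$ for $u(x)=(2\pi)^{-d/2}\int f(\xi)e^{i\xi\cdot x}d\xi$, so $G$ has at most $N$ positive eigenvalues. Also $\operatorname{tr}G=2W/(d+2)$. By Cauchy–Schwarz,
$$\frac{4W^2}{(d+2)^2}\le N\operatorname{tr}G^2=\frac N{(2\pi)^{2d}}\int_{|\zeta|<2}h(|\zeta|/2)\,|\hat\chi(\zeta)|^2d\zeta.\tag{3}$$
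Here $h(|\zeta|/2)$ is the integral of $(1-\xi\cdot(\xi-\zeta))^2$ over the lens $\{|\xi|<1,\ |\xi-\zeta|<1\}$. By the symmetry of the lens,
$$h(r)=2\int_{|\xi|<1,\ \xi_1>r}(1-|\xi|^2+2r\xi_1)^2d\xi,\qquad h(0)=\frac{8\omega_d}{(d+2)(d+4)} .$$
Integration in $\xi_2,\dots,\xi_d$ gives $h=\frac{16\omega_{d-1}}{(d+1)(d+3)}(I_1+I_2+I_3)$. With $\rho=\sqrt{1-r^2}$, the three terms are
$$I_1=\int_r^1(1-v^2)^{\frac{d+3}2}dv\le\tfrac12b_{d+4}\,\rho^{d+4},$$
$$I_2=(d+3)r\int_r^1v(1-v^2)^{\frac{d+1}2}dv=r\rho^{d+3},$$
$$I_3=\tfrac{(d+1)(d+3)}2\,r^2\int_r^1v^2(1-v^2)^{\frac{d-1}2}dv\le\tfrac{d+3}2r^3\rho^{d+1}+\tfrac12r\rho^{d+3}.$$
For $I_1$, substitute $v^2=r^2+\rho^2w^2$ and use $dv\le\rho\,dw$. For $I_3$, integrate by parts and use $r\le v$ in the remaining integral. It follows that
$$I_2+I_3\le\frac r2\rho^{d-1}(1-r^2)(3+dr^2)\le\frac{(d+3)^2}{8d}\,r\rho^{d-1}.$$
At $r=0$ the sum $I_1+I_2+I_3$ equals $b_{d+4}/2$. Hence $h(r)\le h(0)\rho^{d-1}(1+2B_dr)$. Inserting this into (3) proves the lemma. ∎

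**Proposition 9.** Let $m\ge n$ and $a=A_dm^{1-2/d}$. Then
$$\frac WN\le\frac{2(d+2)}{d+4}\Big(\frac{d+2}{d+1}\,a^{\frac d{d+1}}\,W^{-\frac{d-5}{d+1}}+aB_d\,W^{-\frac{d-4}d}\Big).\tag{4}$$

*Proof.* For $s>0$, use $1\le|\zeta|/s+(1-|\zeta|/s)_+$ and $|\hat\chi|\le|\Omega|$. This gives
$$M_0\le \frac{M_1}s+\frac{Ws^d}{d+1}.$$
Choosing $s^{d+1}=M_1/W$, we get $M_0\le\frac{d+2}{d+1}M_1^{d/(d+1)}W^{1/(d+1)}$. Combine this with Lemmas 7 and 8. ∎

## 4. Proofs of Theorems 1 and 2

Scale $\Omega$ so that $\lambda_k=1$. By Lemma 5, $1\le n\le N-k$.

### Bounds for the Dirichlet spectrum

Let $j_{\nu,i}$ be the $i$-th positive zero of the Bessel function $J_\nu$. Put
$$z_d=j_{d/2-1,1},\qquad W_d=\omega_d^2\Big(\frac{z_d}{2\pi}\Big)^d,\qquad R=z_d\Big(\frac W{W_d}\Big)^{1/d}.$$
Then $R$ is the radius of a ball $\Omega^*$ of volume $|\Omega|$. The Li–Yau inequality [LY] and the Faber–Krahn and Krahn–Szegő inequalities [H] give, respectively,
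$$k\le(1+2/d)^{d/2}W<eW,\qquad W\ge W_d,\qquad W\ge2W_d\ \text{ if }k\ge2.\tag{5}$$

We use two facts about Bessel zeros [E]. The function $j_{\nu,1}-\nu$ is increasing for $\nu\ge0$, and $j_{\nu,i+1}-j_{\nu,i}\ge\pi$ for $\nu\ge\frac12$. We claim that, for $d\ge3$,
$$k\le(5/4)^d\,5^{R-z_d}.\tag{6}$$

Luttinger's inequality [L, BLL] states that $\sum_ie^{-t\lambda_i(\Omega)}\le\sum_ie^{-t\lambda_i(\Omega^*)}$ for $t>0$. The function $5^{-R\sqrt\lambda}$ is a positive mixture of the functions $e^{-t\lambda}$. Let $h_\ell$ be the dimension of the space of spherical harmonics of degree $\ell$. Then
$$k\,5^{-R}\le\sum_{\ell\ge0,\,i\ge1}h_\ell\,5^{-j_{d/2-1+\ell,\,i}}\le5^{-z_d}\sum_{\ell\ge0,\,i\ge1}h_\ell\,5^{-\ell-2(i-1)} .$$
Since $\sum_\ell h_\ell x^\ell=(1-x^2)(1-x)^{-d}$, the last sum equals $(5/4)^d$. This proves (6).

### Proof of Theorem 2

For $d\le5$ it suffices that $N-k\ge1$. Let $d\ge6$ and $m=N-k$. In this proof all constants are absolute. We claim that
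$$m\ge c\,d^{-2}W^{\frac{d-5}{d-2}}.\tag{7}$$

If $m>W$, this follows from $m\ge1$. Otherwise $N\le4W$ by (5). Stirling's formula gives $A_d\le C\sqrt d$ and $B_d\le Cd^{3/2}$. Put $y=m^{(d-2)/d}W^{-(d-5)/d}$. Since $W\ge1/e$, inequality (4) yields
$$\tfrac14\le C(\sqrt d\,y)^{d/(d+1)}+Cd^2y .$$
Hence $y\ge cd^{-2}$, which gives (7).

The second assertion of the theorem follows from (7) and $W\ge k/e$. For the first, recall that $j_{\nu,1}=\nu+c_0\nu^{1/3}+O(1)$ with $c_0>0$. By Stirling's formula,
$$\log W_d=d\log(e/2)+c_1d^{1/3}+O(\log d),\qquad c_1>0.$$
Multiplying by $\frac{d-5}{d-2}$ changes this by $O(1)$. So (7) and $W\ge W_d$ give $m\ge c(e/2)^d$. ∎

### Proof of Theorem 1

Suppose that $\mu_{k+d}\ge\lambda_k=1$, that is,
$$N\le k+d-1.\tag{8}$$
Then (4) applies with $m=d-1$. Write it as
$$\frac WN\le F_d(W):=P_d\,W^{-\frac{d-5}{d+1}}+Q_d\,W^{-\frac{d-4}d},$$
where
$$a=A_d(d-1)^{1-2/d},\qquad P_d=\frac{2(d+2)^2}{(d+1)(d+4)}\,a^{\frac d{d+1}},\qquad Q_d=\frac{2(d+2)}{d+4}\,aB_d .$$
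The function $F_d$ is decreasing.

**Case $d\ge18$.** We use the standard bounds
$$\sqrt{\frac{2\pi}{d+1}}\le b_d\le\sqrt{\frac{2\pi}d},\qquad\omega_d^{-2}\le\pi d\,e^{\frac1{3d}}\Big(\frac d{2\pi e}\Big)^d .$$
They give
$$\frac a{d^{3/2}}\le\frac{4\sqrt{2\pi}}{(2\pi e)^2}\Big(\frac d{d-2}\Big)^2\Big(\frac{\pi d\,e^{1/(3d)}}{d-1}\Big)^{2/d}<\frac1{20},$$
$$\frac{B_d}{d^{3/2}}\le\frac{(1+3/d)^2\sqrt{1+5/d}}{8\sqrt{2\pi}}<\frac1{13}.$$
Indeed, the middle expressions decrease in $d$, and at $d=18$ they are below $0.0499$ and $0.0768$.

Since $j_{7,1}>11$, we have $z_d\ge d/2+3$. Hence
$$W\ge W_d\ge\frac{(e/2)^d(1+6/d)^d}{\pi d\,e^{1/(3d)}}\ge w_d:=\frac{55}d\Big(\frac e2\Big)^d>40d .$$
Therefore
$$F_d(W)\le\frac{d^{3/2}}{10}\,w_d^{-13/19}+\frac{d^3}{130}\,w_d^{-7/9}.$$
Both terms decrease in $d$, because $w_{d+1}/w_d>1.28$. At $d=18$ we have $w_d>765$, and the terms are below $0.082$ and $0.257$. Thus $N>2.9W>eW+d-1$. This contradicts (5) and (8).

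**Case $9\le d\le17$.** Put $g_d(W)=\sqrt W\,F_d(W)$. The table below comes from substituting the tabulated zeros $z_d$, shown rounded, into the formulas above. The last column is an upper bound for $R-z_d$ at $W=1500$.

| $d$ | $z_d$ | $W_d\ge$ | $P_d\le$ | $Q_d\le$ | $g_d(W_d)\le$ | $R-z_d\le$ |
|---|---|---|---|---|---|---|
| 9 | 6.9879 | 28.3 | 3.5 | 9.9 | 13.2 | 3.88 |
| 10 | 7.5883 | 42.9 | 3.8 | 11.8 | 12.7 | 3.25 |
| 11 | 8.1826 | 64.8 | 4.1 | 14.0 | 12.1 | 2.71 |
| 12 | 8.7715 | 97.6 | 4.4 | 16.6 | 11.5 | 2.25 |
| 13 | 9.3558 | 146 | 4.8 | 19.5 | 10.9 | 1.84 |
| 14 | 9.9361 | 219 | 5.1 | 22.7 | 10.2 | 1.47 |
| 15 | 10.5128 | 327 | 5.5 | 26.3 | 9.5 | 1.13 |
| 16 | 11.0864 | 488 | 5.9 | 30.3 | 8.9 | 0.81 |
| 17 | 11.6570 | 726 | 6.3 | 34.7 | 8.2 | 0.51 |

The function $g_d$ is convex in $\log W$, and it is decreasing if $d\ge11$. Also $g_9(1500)<13.9$ and $g_{10}(1500)<11$. Hence $g_d<14$ on $[W_d,1500]$.

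If $W\ge1500$, then $N\ge W\sqrt{1500}/14>2.76W>eW+16$. This contradicts (5) and (8). So $W<1500$, and therefore
$$N>W^{3/2}/14.\tag{9}$$
If $k=1$, then (9) and the table give $N>0.37W_d>d$, contrary to (8).

Thus $k\ge2$ and $2W_d\le W<1500$. In view of (6), (8) and (9), we reach a contradiction once we show that
$$(5/4)^d\,5^{R-z_d}+d-1<W^{3/2}/14\qquad\text{for }2W_d\le W\le1500.\tag{10}$$
The left side divided by the right side is a positive combination of $5^RR^{-3d/2}$ and $R^{-3d/2}$. It is therefore convex in $R$, and it suffices to check the endpoints.

* At $W=2W_d$ we have $R-z_d=z_d(2^{1/d}-1)<0.56$. The left side of (10) is below $2.5\,(5/4)^d+d-1$, which is below $W_d$ by the table. The right side exceeds $W_d$, since $2W_d>49$.
* At $W=1500$, the last column shows that the left side is below $3900$. The right side exceeds $4100$.

This proves (10) and Theorem 1. ∎

## 5. Proof of Theorem 3

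We use two restriction theorems. For $d\ge3$, the Stein–Tomas theorem [S] gives $\|Ef\|_4\lesssim\|f\|_2$.

The second is Tao's bilinear theorem [T], in its version for elliptic surfaces and after the parabolic rescaling of [TVV]. Fix $2<p<(d+2)/2$, with conjugate exponent $p'$. Suppose that $f$ and $g$ are supported in subsets of a sufficiently small cap, which have diameter $\lesssim\delta$ and are at distance comparable to $\delta$. Then
$$\|Ef\,\overline{Eg}\|_{p'}\lesssim\delta^{\frac{d+1}p-2}\|f\|_2\|g\|_2.\tag{11}$$

Again let $\lambda_k=1$. By (5) we may assume that $N-k\le W$, so that $N\le4W$. Constants in this section do not depend on $\Omega$ or $k$. Put
$$X(r)=\int_{|\zeta|<r}|\zeta|^2|\hat\chi(\zeta)|^2d\zeta .$$
Fix a smooth radial function $0\le\eta\le1$ that equals $1$ for $|\zeta|\le1$ and vanishes for $|\zeta|\ge3/2$.

**Step 1: a lower bound for $X(r)$.** Lemma 8 gives $\int_{|\zeta|<2}|\hat\chi|^2\gtrsim|\Omega|$. We pass to a smaller ball by Wiener's positivity argument. Take a smooth $\phi\ge0$ supported in $\{|\zeta|<r\}$, with $\phi(0)>0$ and $\hat\phi\ge0$. Since $\chi\ge0$, for every $\zeta_0$ we have
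$$\int\phi(\zeta-\zeta_0)|\hat\chi|^2d\zeta\le\iint\chi(x)\chi(y)\hat\phi(x-y)\,dx\,dy=\int\phi\,|\hat\chi|^2d\zeta.$$
A finite covering now gives $\int_{|\zeta|<r}|\hat\chi|^2\ge c_r|\Omega|$.

Since $|\hat\chi|\le|\Omega|$, the ball $|\zeta|<c_r'|\Omega|^{-1/d}$ contributes at most $c_r|\Omega|/2$ if $c_r'$ is small. Hence
$$X(r)\ge c''_r|\Omega|^{1-2/d}.\tag{12}$$

**Step 2: compression to caps.** For small $r$, let $\Gamma\subset S$ be a cap of radius $r$, and let $K_\Gamma=1_\Gamma K1_\Gamma$. This operator has trace zero and at most $n$ negative eigenvalues. Its trace norm therefore satisfies $\|K_\Gamma\|_{\rm tr}\le2n\|K_\Gamma\|$.

Define $U\in L^1\cap L^2$ by $\hat U=|\zeta|\,\eta(\zeta/r)\hat\chi$, and put
$$Y=\int|\zeta|^2\eta(\zeta/r)|\hat\chi|^2d\zeta\ge X(r).$$
By Stein–Tomas, $\|E^*UE\|\lesssim\|U\|_2\lesssim Y^{1/2}$. On the other hand,
$$-\operatorname{tr}(K_\Gamma E^*UE)=c\iint_{\Gamma\times\Gamma}|\theta-\theta'|^3\,\eta\Big(\frac{\theta-\theta'}r\Big)|\hat\chi(\theta-\theta')|^2d\theta\,d\theta'.$$
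Average this over the centre of $\Gamma$. Two points at distance at most $3r/2$ both lie in $\Gamma$ for a set of centres of measure at least $c_r$. By (2), the average is therefore at least $c_rY$. Thus $c_rY\le n\,Y^{1/2}\sup_\Gamma\|K_\Gamma\|$, and
$$X(r)\le C_r\,n^2\sup_\Gamma\|K_\Gamma\|^2.\tag{13}$$

**Step 3: the norm of $K_\Gamma$.** Take a Whitney decomposition of $\Gamma\times\Gamma$ minus the diagonal, as in [TVV]. Its pieces are products $\tau\times\tau'$, where $\tau$ and $\tau'$ have dyadic size $\delta\lesssim r$ and are at distance comparable to $\delta$. At each scale, each $\tau$ has boundedly many partners $\tau'$.

On such a piece $|\theta-\theta'|\le C\delta$. Define $\chi_\delta$ by $\hat\chi_\delta=\eta(\zeta/C\delta)\hat\chi$. For $f$ supported in $\tau$ and $g$ supported in $\tau'$, comparison of kernels gives
$$\langle Kf,g\rangle=\frac12\int_{\mathbb R^d}\Delta\chi_\delta\;Ef\,\overline{Eg}\,dx .$$
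Since $0\le\chi\le1$, we have $\|\Delta\chi_\delta\|_\infty\lesssim\delta^2$. By Plancherel, $\|\Delta\chi_\delta\|_2\lesssim\delta X(C_0r)^{1/2}$, with $C_0=C_0(d)>1$. Hence
$$\|\Delta\chi_\delta\|_p\lesssim\delta^{2-2/p}X(C_0r)^{1/p}.$$
Hölder's inequality and (11) now give
$$|\langle Kf,g\rangle|\lesssim\delta^{(d-1)/p}X(C_0r)^{1/p}\|f\|_2\|g\|_2 .$$
Sum over the pairs at each scale by Cauchy–Schwarz, and then sum over $\delta$. We obtain $\|K_\Gamma\|\lesssim X(C_0r)^{1/p}$.

**Step 4: iteration.** By (13) and Step 3, there is $r_0=r_0(d)>0$ such that
$$X(r)\le C_r\,n^2X(C_0r)^{2/p}\qquad\text{for }r\le r_0 .$$
By Plancherel, $X(r_0)\lesssim|\Omega|$. Iterating $J$ times and using $n\ge1$, we get
$$X(C_0^{-J}r_0)\le C_J\,n^{2/(1-2/p)}\,|\Omega|^{(2/p)^J}.$$
Together with (12) this gives $n\ge c|\Omega|^\gamma$, where
$$\gamma=\frac12\Big(1-\frac2p\Big)\Big(1-\frac2d-\Big(\frac2p\Big)^J\Big).$$
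For $p$ close to $(d+2)/2$ and $J$ large, we have $\gamma>\beta$. Since $|\Omega|\gtrsim k$ by (5) and $N-k\ge n$, Theorem 3 follows. ∎

## 6. Proof of Theorem 4

Let $\kappa=\sqrt\lambda$. Let $K_\kappa$ be the operator $K$ for the domain $\kappa\Omega$, and let $n_\kappa\ge1$ be its number of negative eigenvalues. By Lemma 5 it suffices to prove $n_\kappa\ge c\kappa^{d-1}$ for large $\kappa$. We do so by estimating $\|K_\kappa\|_{\rm tr}$ from both sides. Constants may now depend on $\Omega$.

**Flat pieces.** Let $\sigma$ be the surface measure on $\partial\Omega$ and $\nu$ the outer normal. For a unit vector $v$, call a measurable set $\Sigma\subset\partial\Omega$ *$(v,\varepsilon)$-flat* if
$$|\nu(x)-v|<\varepsilon\quad\text{and}\quad|(x-y)\cdot v|\le\varepsilon|x-y|\qquad\text{for all }x,y\in\Sigma .$$

For each $\varepsilon>0$, the boundary is, up to a null set, a countable disjoint union of such sets. Indeed, by Rademacher's theorem, for almost every $x$ there is an integer $l$ such that $|(y-x)\cdot\nu(x)|\le\frac\varepsilon2|y-x|$ for all $y\in\partial\Omega$ with $|y-x|<1/l$. Sort the points $x$ by $l$ and by an approximation $v$ of $\nu(x)$ to within $\varepsilon/2$. Then cut into pieces of diameter less than $1/l$.

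For $\varphi\in C^\infty(S)$ define $\mathcal R_{\Sigma,\varphi}:L^2(S)\to L^2(\Sigma,\sigma)$ by
$$\mathcal R_{\Sigma,\varphi}f(x)=\kappa^{(d-1)/2}E(\varphi f)(\kappa x).$$
For every measurable $\Sigma$,
$$\|\mathcal R_{\Sigma,\varphi}\|_{\rm HS}^2=\tfrac12(2\pi)^{-d}\kappa^{d-1}\sigma(\Sigma)\|\varphi\|_2^2.\tag{14}$$
If $\Sigma$ is $(v,\varepsilon)$-flat and $|\theta\cdot v|\ge2\varepsilon$ on $\operatorname{supp}\varphi$, then also
$$\sup_\kappa\|\mathcal R_{\Sigma,\varphi}\|<\infty.\tag{15}$$

To see (15), note that the critical points $\pm(x-y)/|x-y|$ of $\theta\mapsto\theta\cdot(x-y)$ stay at distance at least $\varepsilon$ from $\operatorname{supp}\varphi$. By integration by parts, the kernel of $\mathcal R\mathcal R^*$ is $O\big(\kappa^{d-1}(1+\kappa|x-y|)^{-d}\big)$. Balls of radius $r$ have $\sigma$-measure $O(r^{d-1})$, so Schur's test applies.

**Upper bound.** Put $\theta_0=1$. Green's formula gives
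$$|\langle K_\kappa f,f\rangle|\le\sum_{j=0}^d\|\mathcal R_{\partial\Omega,\theta_j}f\|^2.\tag{16}$$
Given a small $\varepsilon>0$, split $\partial\Omega$ into finitely many $(v_i,\varepsilon)$-flat sets $\Sigma_i$ and a remainder of measure less than $\varepsilon$. Choose smooth functions $0\le\varphi_i\le1$ that vanish for $|\theta\cdot v_i|\le2\varepsilon$ and equal $1$ for $|\theta\cdot v_i|\ge3\varepsilon$. Then $\|1-\varphi_i\|_2^2\le C\varepsilon$. On $\Sigma_i$ write $\theta_j=\theta_j\varphi_i+\theta_j(1-\varphi_i)$.

Sum (16) over orthonormal eigenvectors for the negative eigenvalues of $K_\kappa$. Use (15) for the terms containing $\varphi_i$. Use (14) for the terms containing $1-\varphi_i$ and for the remainder set. Since $\operatorname{tr}K_\kappa=0$, we obtain
$$\|K_\kappa\|_{\rm tr}\le C_\varepsilon n_\kappa+C\varepsilon\kappa^{d-1},\tag{17}$$
with $C$ independent of $\varepsilon$ and $\kappa$.

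**Lower bound.** Fix a $(v,\frac1{20})$-flat set $\Sigma$ of positive measure and a unit vector $v'\perp v$. Let $\varphi_\pm\ge0$ be smooth, and positive exactly on the open caps $|\theta-(v'\pm v)/\sqrt2|<\frac1{10}$. For $x\in\Sigma$ put
$$f_x^\pm(\theta)=\varphi_\pm(\theta)e^{-i\kappa\theta\cdot x}.$$
By (15), $\kappa^{d-1}\int_\Sigma|\langle g,f_x^\pm\rangle|^2d\sigma(x)\le C\|g\|^2$ for all $g\in L^2(S)$. Expanding $K_\kappa$ in eigenvectors and using Cauchy–Schwarz, we get
$$\kappa^{d-1}\int_\Sigma|\langle K_\kappa f_x^+,f_x^-\rangle|\,d\sigma(x)\le C\|K_\kappa\|_{\rm tr}.\tag{18}$$

Let $\Phi=E\varphi_+\overline{E\varphi_-}$. The map $(\theta,\theta')\mapsto\theta-\theta'$ is a submersion on $\operatorname{supp}\varphi_+\times\operatorname{supp}\varphi_-$, because $\theta\neq\pm\theta'$ there. Hence
$$\Phi(z)=\int\psi(\zeta)e^{i\zeta\cdot z}d\zeta$$
with $\psi\ge0$ smooth and supported in $|\zeta-\sqrt2v|\le\frac15$. In particular, $\Phi$ is a Schwartz function. Rotating the two centres shows that $\psi(\sqrt2\nu)>0$ for every unit vector $\nu$ with $|\nu-v|<\frac1{20}$.

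For almost every $x\in\Sigma$, the sets $\kappa(\Omega-x)$ converge locally in measure to the half-space $\{z\cdot\nu(x)<0\}$ as $\kappa\to\infty$. Therefore
$$\langle K_\kappa f_x^+,f_x^-\rangle=\frac12\int_{\kappa(\Omega-x)}\Delta\Phi\;\longrightarrow\;\frac12\int_{\nu(x)^\perp}\partial_{\nu(x)}\Phi=\frac i2(2\pi)^{d-1}\int_0^\infty t\,\psi(t\nu(x))\,dt\neq0 .$$
By (18) and Fatou's lemma, $\liminf_{\kappa\to\infty}\kappa^{1-d}\|K_\kappa\|_{\rm tr}>0$.

Choosing $\varepsilon$ small in (17) now gives $n_\kappa\ge c\kappa^{d-1}$ for large $\kappa$. This proves the first assertion of Theorem 4. The second follows from the Li–Yau bound $\lambda_k\ge c\,k^{2/d}$. ∎

## References

[BLL] H. J. Brascamp, E. H. Lieb, J. M. Luttinger, *A general rearrangement inequality for multiple integrals*, J. Funct. Anal. 17 (1974).

[BLP] R. Benguria, M. Levitin, L. Parnovski, *Fourier transform, null variety, and Laplacian's eigenvalues*, J. Funct. Anal. 257 (2009).

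[E] Á. Elbert, *Some recent results on the zeros of Bessel functions and orthogonal polynomials*, J. Comput. Appl. Math. 133 (2001).

[F1] N. Filonov, *On an inequality for the eigenvalues of the Dirichlet and Neumann problems for the Laplace operator*, Algebra i Analiz 16 (2004).

[F2] N. Filonov, *Inequalities between Dirichlet and Neumann eigenvalues in large dimensions*, arXiv:2606.30120.

[F3] N. Filonov, *On the inequality $\mu_3<\lambda_1$ for the eigenvalues of the Laplace operator*, arXiv:2610.13180.

[FG] P. Freitas, M. Gama, *On the (growing) gap between Dirichlet and Neumann eigenvalues*, arXiv:2405.18079.

[Fr] L. Friedlander, *Some inequalities between Dirichlet and Neumann eigenvalues*, Arch. Rational Mech. Anal. 116 (1991).

[H] A. Henrot, *Extremum Problems for Eigenvalues of Elliptic Operators*, Birkhäuser, 2006.

[K] P. Kröger, *Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space*, J. Funct. Anal. 106 (1992).

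[L] J. M. Luttinger, *Generalized isoperimetric inequalities*, J. Math. Phys. 14 (1973).

[LMP] M. Levitin, D. Mangoubi, I. Polterovich, *Topics in Spectral Geometry*, AMS, 2023.

[LR] V. Lotoreichik, J. Rohleder, *Eigenvalue inequalities for the Laplacian with mixed boundary conditions*, J. Differential Equations 263 (2017).

[LW] H. A. Levine, H. F. Weinberger, *Inequalities between Dirichlet and Neumann eigenvalues*, Arch. Rational Mech. Anal. 94 (1986).

[LY] P. Li, S.-T. Yau, *On the Schrödinger equation and the eigenvalue problem*, Comm. Math. Phys. 88 (1983).

[P] L. E. Payne, *Inequalities for eigenvalues of membranes and plates*, J. Rational Mech. Anal. 4 (1955).

[R] J. Rohleder, *Inequalities between Neumann and Dirichlet Laplacian eigenvalues on planar domains*, arXiv:2306.12922; *A strict Neumann–Dirichlet eigenvalue inequality on planar domains*, arXiv:2611.31134.

[S] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.

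[SF] Yu. Safarov, N. Filonov, *Asymptotic estimates of the difference between the Dirichlet and Neumann counting functions*, Funct. Anal. Appl. 44 (2010).

[T] T. Tao, *A sharp bilinear restriction estimate for paraboloids*, Geom. Funct. Anal. 13 (2003).

[TVV] T. Tao, A. Vargas, L. Vega, *A bilinear approach to the restriction and Kakeya conjectures*, J. Amer. Math. Soc. 11 (1998).

[TZ] Q. Tang, H. Zhang, *Neumann–Dirichlet eigenvalue comparison at the first Dirichlet threshold in the plane*, arXiv:2609.05893.
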